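\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\NN}{\mathbb N}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Ocal}{\mathcal O}
\newcommand{\Xcal}{\mathcal X}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Scal}{\mathcal S}
\newcommand{\oM}{\overline M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\gp}{\mathrm{gp}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\tpi}{2\pi\mathrm i}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\seg}{s}
\DeclareMathOperator{\Spec}{Spec}
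\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\loc}{loc}

\begin{document}
\title{\textbf{Grothendieck Riemann--Roch for $r$th roots\\ on twisted families of any dimension}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Chiodo's formula gives the Chern character of the direct image of the universal $r$th root on twisted nodal curves. We prove such a formula for twisted log smooth families of every relative dimension. The toroidal singularities, the base and the characteristic are arbitrary, and the root may be replaced by any vector bundle. The answer is a sum, over contact orders, of weighted Segre classes evaluated at $\tpi$. For curves, this sum is the Fourier expansion of Chiodo's Bernoulli polynomials.
\end{abstract}

\tableofcontents

\section{Introduction}
When a variety degenerates, an $r$th root of a line bundle need not extend to the limit, and one adds stabilizers along the singular strata to make it extend. For curves, Chiodo \cite{Ch} computed the Chern character of the direct image of the extended root. Theorem \ref{thm:main} below solves the same problem for log smooth families of any dimension. These families need not have normal crossings fibres, or even be local complete intersections.

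\subsection{Main theorem: a sum over contact orders}

\paragraph{The case of curves.}
Let $\Scal$ be the universal $r$th root of $(\omega^{\log})^{\otimes s}(-\sum m_i[x_i])$ on the universal twisted curve over $\Mbar^r_{g,n}$. Generalizing Mumford \cite{Mu}, Chiodo \cite[Thm.~1.1.1]{Ch} proved
\begin{multline}\label{eq:chiodo}
\ch_d(R^\bullet\pi_*\Scal)=\frac{B_{d+1}(s/r)}{(d+1)!}\kappa_d-\sum_{i=1}^n\frac{B_{d+1}(m_i/r)}{(d+1)!}\psi_i^d\\
+\frac r2\sum_{q=0}^{r-1}\frac{B_{d+1}(q/r)}{(d+1)!}(j_q)_*\gamma_{d-1}.
\end{multline}
The source of $j_q$ parametrizes nodes with ordered branches at which $\Scal$ has multiplicity $q$. The classes $\psi,\widehat\psi$ are cotangent to the two coarse branches, and $\gamma_d=\sum_{i+j=d}(-\psi)^i\widehat\psi^j$.

There are versions of \eqref{eq:chiodo} for maps to a target \cite{Ts,JPPZ} and for other line bundles \cite{PRZ}. Chiodo and Holmes \cite{CH} extended it to roots of any line bundle on any family of prestable curves, with $r$ prime to the characteristic. All these results concern nodal curves.

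Our starting point is that the contribution of a node is a Fourier series:
\begin{equation}\label{eq:node}
\sum_{d\ge1}\frac{B_{d+1}(q/r)}{(d+1)!}\gamma_{d-1}
=\sum_{\nu\in\ZZ\setminus0}\frac{e^{-\tpi\nu q/r}}{(-\psi+\tpi\nu)(-\widehat\psi-\tpi\nu)}.
\end{equation}
The denominator is the equivariant Euler class for the action with weights $(\nu,-\nu)$ on the two branches, with the equivariant parameter set to $\tpi$. It is in this form that the formula generalizes.

\paragraph{The case of any dimension.}
Precise definitions are in Section \ref{sect:setup}. A \emph{twisted family} $\pi\colon\Xcal\to B$ consists of a projective, log smooth, saturated morphism $f\colon X\to B$ and a root stack $\Xcal\to X$ which is again saturated over $B$. We write $T$ for the relative logarithmic tangent bundle.

Locally, $f$ is modelled on a morphism of toric varieties. A \emph{contact order} at a point of $X$ is a one-parameter subgroup of the model which fixes the point and acts trivially on the base. Contact orders form a scheme $I(X/B)$. A connected component $Z$ of this scheme has a map $f_Z\colon Z\to B$ and carries two classes.
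\begin{itemize}
\item The group $\Gm$ acts on the normal cone of $Z\to X$. Localizing the fundamental class of the cone to its vertex gives the \emph{weighted Segre class} $\seg_Z(z)\in A_*(Z)[z^{\pm1}]$. If the cone is a vector bundle, this is its inverse equivariant Euler class.
\item A vector bundle $E$ on $\Xcal$ splits over $Z$ into eigenbundles $E_a$ with $a\in\QQ/\ZZ$. We put $\ch_Z(E)=\sum_a e^{\tpi a}\ch(E_a)$.
\end{itemize}

To form a sum over the components we need them to be quasi-compact. If the boundary has horizontal components, such as markings, we also need a summation rule. It uses an integer $h_Z$, the total contact order with the horizontal boundary. We call $f$ \emph{admissible} when both requirements are met (Definition \ref{def:adm}), and we set
\[
\sum\nolimits^+_Z c_Z=\lim_{\varepsilon\to0^+}\sum_Z w(\varepsilon h_Z)\,c_Z,
\qquad w(y)=\int_0^1e^{\tpi yv}\,dv.
\]
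Without horizontal boundary one takes $h_Z=0$, and this is an ordinary sum.

\begin{thm}\label{thm:main}
Let $\pi\colon\Xcal\to B$ be a twisted family of any relative dimension over a variety $B$, in any characteristic. Let $E$ be a vector bundle on $\Xcal$.
\begin{enumerate}
\item[(i)] If $f$ is admissible, then in $A_*(B)\otimes\CC$ we have
\begin{equation}\label{eq:main}
\ch(R^\bullet\pi_*E)\cap[B]=\sum\nolimits^+_Z\,(f_Z)_*\Big(\td(T)\,\ch_Z(E)\cap\seg_Z(\tpi)\Big),
\end{equation}
where $Z$ runs over the connected components of $I(X/B)$. The terms span a finite-dimensional vector space, and the series converges absolutely for each $\varepsilon>0$.
\item[(ii)] For arbitrary $f$, after an alteration of $B$ there is an admissible subdivision $X'\to X$ such that \eqref{eq:main} holds with $I(X'/B)$ in place of $I(X/B)$.
\end{enumerate}
\end{thm}

The base may be singular, all fibres may be singular, and the characteristic may divide the orders of the stabilizers. Twisted families and admissibility are stable under base change, so the theorem determines $\ch(R^\bullet\pi_*E)$ as an operational class. Over a Deligne--Mumford base it is applied to a finite cover by a scheme. Like \eqref{eq:chiodo}, it says nothing about torsion.

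\subsection{Applications}

\paragraph{Explicit formulae.}
For curves, \eqref{eq:main} is \eqref{eq:chiodo}; see \S\ref{sect:curves}. For normal crossings fibres of any dimension it becomes a finite sum over the multiple loci, whose coefficients are integrals of products of Bernoulli functions (Corollary \ref{cor:nc}). We also deduce that Mumford's relation for the Hodge bundle extends to every twisted family (Corollary \ref{cor:dR}).

\paragraph{Related Riemann--Roch formulae.}
When $\Xcal$ and $B$ are smooth Deligne--Mumford stacks over $\CC$, To\"en's theorem \cite{To} computes $\ch(R^\bullet\pi_*E)$ as a sum over the inertia stack with cyclotomic coefficients; compare \cite{BrV} for simplicial toric varieties. Formula \eqref{eq:main} needs no smoothness, and the twisting enters it only through $\ch_Z(E)$. A Riemann--Roch theorem of a different kind for infinite root stacks of simple normal crossings pairs is in \cite{SST}.

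Several ideas below come from earlier work. Passing to a resolution of the coarse space is Chiodo's method. Averaging over parabolic twists is due to Iyer and Simpson \cite{IS1}, and our identity \eqref{eq:parabolic} is a form of their formulae; we average only over twists coming from the base. Invariance under subdivision is used for curves in \cite{LMN}. Contact orders of both signs come from \cite{ACGS}. The series of Lemma \ref{lem:fourier} are multiple Bernoulli series \cite{Sz}, and Poisson summation is a standard way to count lattice points, see \cite{DLR}.

\subsection{Terminology}
We work over an algebraically closed field $\Bbbk$. Schemes are separated and, except for $I(X/B)$, of finite type. Varieties are integral. Chow groups have rational coefficients. For a divisor class $D$ we write $\td(D)=D/(1-e^{-D})$, and $\{y\}$ is the fractional part of $y$.

\begin{notn}
Log structures $M$ are fine and saturated, and $\oM=M/\Ocal^*$. A section $m$ of $\oM^{\gp}$ defines a line bundle $\Ocal(m)$, which has a section $x^m$ if $m\in\oM$. For a monoid $P$ we put $A_P=\Spec\Bbbk[P]$, and $\Acal_P$ is the stack quotient of $A_P$ by its torus. A \emph{subdivision} is a projective morphism which, in charts, is the pullback of a toric modification of $A_P$. An \emph{alteration} of $B$ is a morphism of log schemes from a variety which is proper, surjective and generically finite.
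\end{notn}

\begin{notn}
Chern classes of a vector bundle on a root stack over a scheme $W$ act on $A_*(W)$. One lifts a cycle to a reduced scheme which is proper and surjective over the root stack, applies the Chern class there, and pushes forward. Such schemes exist by \cite[Thm.~2.7]{EHKV}, and the result is well defined by proper descent \cite[Thm.~1.8]{Ki}.
\end{notn}

\subsection{Structure of the paper}
Section \ref{sect:setup} defines the terms of \eqref{eq:main} and proves their birational invariance. Section \ref{sect:GRR} contains the proof of the theorem and the case of curves. Section \ref{sect:appl} gives the applications.

\section{Twisted families and their contact orders}\label{sect:setup}

\subsection{Twisted families}
An integral morphism of log schemes is \emph{saturated} if its base changes to saturated log schemes remain saturated. Such base changes are the usual ones on underlying schemes. For a saturated local homomorphism $Q\to P$ of sharp monoids, $A_P\to A_Q$ is flat with reduced fibres; see \cite{Tsu}.

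\begin{defn}
Let $f\colon X\to B$ be projective, log smooth, saturated and of pure relative dimension. Let $\Xcal\to X$ be the root stack \cite{BV} attached to a coherent saturated sheaf of monoids $\oM_X\subset\oM_\Xcal\subset\frac1r\oM_X$, for some $r\ge1$. We call $\pi\colon\Xcal\to B$ a \emph{twisted family} if $f^{-1}\oM_B\to\oM_\Xcal$ is saturated.
\end{defn}

By \cite{Ol1}, log smoothness means that for local charts $Q\to P$ the morphism
\begin{equation}\label{eq:chart}
X\longrightarrow B\times_{\Acal_Q}\Acal_P
\end{equation}
is smooth. Its relative tangent bundle is $T$. Locally $\Xcal=X\times_{\Acal_P}\Acal_{P'}$ with $P\subset P'\subset\frac1rP$. So $\Xcal$ is tame and flat over $B$, and $R^\bullet\pi_*E$ is a perfect complex compatible with base change. The stabilizers are diagonalizable, so \'etale locally on $X$ the bundle $E$ is a sum of line bundles $\Ocal(m)$ with $m\in\oM_\Xcal^{\gp}$.

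\begin{exa}
Projective families of twisted curves are twisted families \cite{Ol2}. More generally, let $X_0\to B_0$ be projective, log smooth and saturated, and consider the induced morphism of $r$th root stacks. Its pullback to any scheme is a twisted family. If $B_0$ is toroidal and $r$ is invertible, logarithmic purity \cite[Thm.~7.6]{Il} extends any $r$th root of a line bundle of $X_0$ from the complement of the boundary to the root stack. In characteristic zero, every projective family with geometrically integral generic fibre has such a model after an alteration \cite{AK}.
\end{exa}

\subsection{Contact orders}
The following definitions apply to $X$ and also to its subdivisions. Put $\oM_{X/B}=\oM_X^{\gp}/f^{-1}\oM_B^{\gp}$.

\begin{defn}
A \emph{contact order} over a scheme $W$ is a morphism $g\colon W\to X$ together with a homomorphism $\nu\colon g^{-1}\oM_{X/B}\to\ZZ$, such that $g^*x^m=0$ whenever $\nu(m)\ne0$. The functor of contact orders is denoted by $I(X/B)$.
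\end{defn}

Over the domain of a chart we have
\begin{equation}\label{eq:I}
I(X/B)=\bigsqcup_{\nu\in\Hom(P^{\gp}/Q^{\gp},\ZZ)}V\big(x^m: m\in P,\ \nu(m)\ne0\big).
\end{equation}
Hence $I(X/B)$ is a scheme, unramified over $X$, and its quasi-compact components are finite over $X$. The locus $\nu=0$ is a copy of $X$. For saturated $f$, the formation of $I(X/B)$ commutes with base change.

\begin{defn}\label{def:adm}
The morphism $f$ is \emph{admissible} if the following conditions hold.
\begin{enumerate}
\item[(A1)] The connected components of $I(X/B)$ are quasi-compact.
\item[(A2)] There is a section $h\in\Gamma(X,\oM_{X/B})$ such that $\nu(h)>0$ for every nonzero contact order $\nu$, at a point $x$, which is nonnegative on $\oM_{X,x}$.
\end{enumerate}
We fix any such $h$ and write $h_Z$ for the constant value of $\nu(h)$ on $Z$.
\end{defn}

Without horizontal boundary there are no nonzero nonnegative contact orders, and $h=0$ satisfies (A2). Both conditions hold if $\oM_X$ is generated by finitely many global sections: their values determine $\nu$, and their sum can be taken as $h$. They also hold for curves and for normal crossings fibres, where we shall list the components.

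\begin{rem}[weights]\label{rem:weights}
Choose charts with $Q\subset P$. Put $Y=B\times_{A_Q}A_P$, and let $H$ be the diagonalizable group with characters $P^{\gp}/Q^{\gp}$. Then \eqref{eq:chart} is a smooth map $X\to[Y/H]$. A component $Z$ is locally the preimage of the fixed scheme $Y^\nu$ of a cocharacter $\nu\colon\Gm\to H$.

Since $\nu$ is central and acts trivially on $Y^\nu$, the group $\Gm$ acts on the pullback to $Z$ of any $H$-equivariant scheme or sheaf over $Y^\nu$. The coordinate $x^m$ is scaled with weight $\nu(m)$. A change of chart multiplies monomials by units. This is a translation by the torus, and it commutes with $\nu$. The local actions therefore glue. As \eqref{eq:chart} is flat, this applies to all the schemes and sheaves over $Z$ which we construct from monomial ideals, on $X$ or on a subdivision of $X$.
\end{rem}

Over a reduced scheme mapping to $Z\times_X\Xcal$, let $E_a\subset E$ be the sum of the local summands $\Ocal(m)$ with $\nu(m)\equiv a\bmod\ZZ$. These are the eigenbundles of the homomorphism from $\mu_r$ to the stabilizer defined by $\nu$, so they are defined globally. This defines $\ch_Z(E)=\sum_ae^{\tpi a}\ch(E_a)$.

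\subsection{Weighted Segre classes}
Let $z$ be the first Chern class of the standard character of $\Gm$. For any $\Gm$-scheme $W$, the localization theorem \cite{EG1} says that pushforward is an isomorphism
\[
A_*(W^{\Gm})[z^{\pm1}]\xrightarrow{\ \sim\ }A_*^{\Gm}(W)[z^{-1}].
\]
We write $\loc$ for its inverse. It commutes with proper equivariant pushforward and with the Gysin maps of invariant functions.

The morphism $Z\to X$ is \'etale locally a closed immersion, so it has a normal cone $C_Z$. By Remark \ref{rem:weights}, $\Gm$ acts on $C_Z$. The ideal in \eqref{eq:I} is generated by elements of nonzero weight, so the fixed locus is the vertex $Z$.

\begin{defn}
For $Z$ quasi-compact, put $\seg_Z(z)=\loc[C_Z]\in A_*(Z)[z^{\pm1}]$.
\end{defn}

If $Z$ is cut out by a regular sequence $x^{m_1},\dots,x^{m_k}$, then
\begin{equation}\label{eq:regular}
\seg_Z(z)=\frac{[Z]}{\prod_i\big({\rm c}_1\Ocal(m_i)+\nu(m_i)z\big)}.
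\end{equation}
The next lemma needs an argument because $\Gm$ does not act on $X$.

\begin{lem}\label{lem:inv}
Let $\rho\colon X'\to X$ be one of the following:
\begin{enumerate}
\item[(a)] the base change along an alteration of $B$ of degree $\delta$;
\item[(b)] a subdivision with $X'$ of pure dimension $\dim X$ and $\rho_*[X']=[X]$, in which case we set $\delta=1$.
\end{enumerate}
Let $Z$ be a quasi-compact component of $I(X/B)$, and let $Z'$ be its preimage in the scheme of contact orders of $X'$. Then $Z'\to Z$ is proper and $\rho_*\seg_{Z'}=\delta\seg_Z$.
\end{lem}

\begin{proof}
By \eqref{eq:I}, $Z'$ is the fixed scheme of $\Gm$ in $Z\times_XX'$, so it is proper over $Z$. We describe our constructions \'etale locally, where $Z$ is closed in $X$; those which lie over $Z$ descend to $Z$.

Let $\mathfrak a\subset\mathfrak b$ be the ideals of $\rho^{-1}(Z)$ and $Z'$ in $X'$, and let $C$ be the normal cone of $\mathfrak a$. The map $C\to C_Z$ is proper and equivariant. It sends the cycle $[C]$ to $\delta[C_Z]$, by \cite[Lem.~4.2 and the proof of Prop.~4.2(a)]{Fu}. So it is enough to prove
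\begin{equation}\label{eq:twocones}
\loc[C]=\loc[C_{Z'}]\quad\text{in }A_*(Z')[z^{\pm1}].
\end{equation}
In case (a) we have $\mathfrak a=\mathfrak b$, and there is nothing to prove. In case (b), consider
\[
R=\bigoplus_{i,j\in\ZZ}\mathfrak a^i\mathfrak b^j\,\xi^{-i}\eta^{-j}\ \subset\ \Ocal_{X'}[\xi^{\pm1},\eta^{\pm1}],
\]
where nonpositive powers of an ideal mean $\Ocal_{X'}$. Put $W_1=\Spec R/\xi R$ and $W_2=\Spec R/\eta R$. They have pure dimension $\dim X+1$. Both lie over $Z$, because $\mathfrak a\subset\xi R\cap\eta R$. So they carry $\Gm$-actions for which $\xi$ and $\eta$ are invariant. Over $\eta\ne0$ the scheme $W_1$ is the constant family with fibre $C$. Over $\xi\ne0$ the scheme $W_2$ is the constant family with fibre $C_{Z'}$.

The algebra $R$ is generated over $\Ocal_{X'}[\xi,\eta]$ by elements of nonzero weight. The fixed loci of $W_1$ and $W_2$ are therefore closed in $Z'\times\mathbb A^1$. A class on $Z'\times\mathbb A^1$ has the same restriction at $0$ and at $1$. Hence, as classes on $Z'$,
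\[
\loc[C]=\loc\big(\eta^![W_1]\big),\qquad\loc[C_{Z'}]=\loc\big(\xi^![W_2]\big),
\]
where $\eta^!$ and $\xi^!$ are the Gysin maps to $W_1\cap W_2$.

We compare these classes in equivariant $K$-theory. The elements $\xi$ and $\eta$ are nonzerodivisors of $R$. Multiplication by $\eta$ on $R/\xi R$ and multiplication by $\xi$ on $R/\eta R$ have the same cokernel. Their kernels are both equivariantly isomorphic to $(\xi R\cap\eta R)/\xi\eta R$. Thus $\eta^![\Ocal_{W_1}]=\xi^![\Ocal_{W_2}]$. The equivariant Riemann--Roch transformation (\cite[Thm.~18.3]{Fu}, \cite{EG2}) commutes with these Gysin maps. It sends $[\Ocal_{W_i}]$ to $[W_i]$ plus terms of lower dimension. In dimension $\dim X$ we obtain $\eta^![W_1]=\xi^![W_2]$, which proves \eqref{eq:twocones}.
\end{proof}

\section{Grothendieck Riemann--Roch for twisted families}\label{sect:GRR}

\subsection{The proof of the main theorem}

\begin{notn}[Bernoulli functions]
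The Bernoulli polynomials are defined by $te^{yt}/(e^t-1)=\sum_pB_p(y)t^p/p!$. We put
\begin{equation}\label{eq:beta}
\beta(y,D)=\frac{\td(D)e^{-\{y\}D}-1}{D}=-\sum_{d\ge0}\frac{B_{d+1}(\{y\})}{(d+1)!}(-D)^d.
\end{equation}
For $p\ge1$, the Fourier series of $-B_p(\{y\})/p!$ is $\sum_{\nu\ne0}e^{\tpi\nu y}(\tpi\nu)^{-p}$. So the Fourier series of $\beta(y,D)$ is $\sum_{\nu\ne0}e^{\tpi\nu y}/(D+\tpi\nu)$.
\end{notn}

\begin{lem}\label{lem:fourier}
Let $J$ be a finite set and let $c=(c_{ji})$ be an integer matrix, with $0\le j\le l$ and $i\in J$. Let $\Lambda\subset\ZZ^J$ be its kernel. Let $h\colon\Lambda\to\ZZ$ be a linear form which is positive on each standard basis vector that lies in $\Lambda$. Write $(uc)_i=\sum_ju_jc_{ji}$. For $a\in\RR^J$ we have
\[
\int_{[0,1]^{l+1}}\prod_{i\in J}\beta\big(a_i+(uc)_i,D_i\big)\,du
=\lim_{\varepsilon\to0^+}\sum_{\substack{\nu\in\Lambda\\ \text{all }\nu_i\ne0}}\frac{w(\varepsilon h(\nu))\,e^{\tpi\,a\cdot\nu}}{\prod_{i\in J}(D_i+\tpi\nu_i)},
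\]
coefficientwise in the variables $D_i$. The series converges absolutely for each $\varepsilon>0$.
\end{lem}

\begin{proof}
We may take $J=\{1,\dots,k\}$ with $k\ge1$. Put $b_0=1+|h(\nu)|$ and $b_i=|\nu_i|$. For fixed $\varepsilon$, each coefficient of the summand is $O(1/(b_0\cdots b_k))$. The inequality of arithmetic and geometric means gives
\[
\frac1{b_0\cdots b_k}\le\sum_{i=0}^k\ \prod_{j\ne i}b_j^{-1-1/k}.
\]
By the hypothesis on $h$, any $k$ of the forms $h,\nu_1,\dots,\nu_k$ embed $\Lambda$ in $\ZZ^k$. So the right hand side is summable.

Extend $h$ to a vector $(h_i)\in\RR^J$. If the $i$th column of $c$ vanishes, then $h_i>0$. Thus each
\[
y_i=a_i+(uc)_i+\varepsilon vh_i
\]
is a nonconstant affine function of $(u,v)\in[0,1]^{l+2}$, and it is nonintegral almost everywhere. For $0<\lambda<1$, replace $\beta$ by its Abel mean, which multiplies the $\nu$th Fourier coefficient by $\lambda^{|\nu|}$. Integrate $\prod_i\beta(y_i,D_i)$ term by term over $(u,v)$. The result is the series of the lemma with the extra factors $\lambda^{\sum|\nu_i|}$.

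Abel means of a bounded function are uniformly bounded, and they converge at its points of continuity. Letting $\lambda\to1$, we find that the series equals $\int\prod_i\beta(y_i,D_i)\,du\,dv$. Finally let $\varepsilon\to0^+$ and apply bounded convergence. For the vanishing columns of $c$ this uses $h_i>0$ and the right continuity of $\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
In Step 1 we pass to a model with normal crossings. In Step 2 we find a family of vector bundles on this model, all with direct image $R^\bullet\pi_*E$. In Step 3 we compute their Chern characters, and in Step 4 we average the usual Riemann--Roch formula over the family. In Step 5 we expand the result in a Fourier series and push it down to $X$.

\medskip\noindent Step 1. \emph{The model.}
There is an \'etale morphism from a variety $V\to B$ such that $M_B|_V=\Ocal_V^*\oplus Q$, where $Q$ is sharp and $Q\setminus0$ maps to $0\in\Ocal_V$. Choose a homomorphism $\ell\colon Q\to\NN$ with $\ell^{-1}(0)=0$. By \cite[Thm.~4.1]{dJ} there are a smooth quasi-projective alteration $B'$ of the scheme $B$ and a simple normal crossings divisor $\Delta=\Delta_1+\dots+\Delta_l$ on $B'$, such that $B'\setminus\Delta\to B$ factors through $V$.

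On $B'$, a local section of $M_B$ gives a pair $(\varphi,\ell)$, where $\varphi$ is a unit away from $\Delta$ and $\ell\in\NN$. If $\ell=0$, then $\varphi$ is regular. By coherence and quasi-compactness, there is an integer $N$ such that always $\dv\varphi+N\ell\Delta\ge0$. The sheaf of all pairs satisfying this inequality is a log structure on $B'$: send $(\varphi,0)$ to $\varphi$, and the other pairs to $0$. It receives a map from $M_B$.

We replace $B$ by $B'$ and pull back the family. For part (i), this is allowed by Lemma \ref{lem:inv}(a) and the projection formula. Now $\oM_B$ has global sections $t_0,\dots,t_l$ whose nonzero germs form a basis of each stalk. The section $x^{t_j}$ defines $\Delta_j$ for $j\ge1$, and $x^{t_0}=0$. We also write $\Delta_j={\rm c}_1\Ocal(t_j)$ for $0\le j\le l$.

The variety $B$ is smooth over the divisor $\{x^{t_0}=0\}$ of $\Acal_{\NN^{l+1}}$. By \eqref{eq:chart}, every log smooth $B$-scheme therefore has the following property in each chart $P$:
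\begin{equation}\label{eq:divisor}
\text{it is smooth over the Cartier divisor }\{x^{t_0}=0\}\subset\Acal_P.
\end{equation}

Barycentric subdivision and toric resolution give a subdivision $\rho\colon X'\to X$ with global sections $e_1,\dots,e_k$ of $\oM_{X'}$ whose nonzero germs form a basis of each stalk. See \cite[Prop.~1.3.1 and \S4]{ACMW}; the construction is combinatorial and does not depend on the characteristic. We write $D_i$ both for the zero scheme of $x_i=x^{e_i}$ and for ${\rm c}_1\Ocal(e_i)$. After splitting the $e_i$, we may assume that each $D_i$ is connected. Then
\[
t_j=\sum\nolimits_ic_{ji}e_i\qquad\text{with constants }c_{ji}\in\NN.
\]

The morphism $f'=f\circ\rho$ is projective, log smooth and admissible. It need not be flat. By \eqref{eq:divisor}, $X'$ is smooth over the divisor $\{\prod_ix_i^{c_{0i}}=0\}$ of $\Acal_{\NN^k}$. So $X'$ is a local complete intersection of pure dimension $\dim X$, and the virtual tangent bundle of $f'$ is
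\begin{equation}\label{eq:tangent}
T+\sum_{i=1}^k\big(\Ocal(e_i)-1\big)-\sum_{j=0}^l\big(\Ocal(t_j)-1\big).
\end{equation}
A toric modification pushes $\dv x^{t_0}$ forward to $\dv x^{t_0}$. By flat pullback, $\rho_*[X']=[X]$.

\medskip\noindent Step 2. \emph{Twisting by fractions of the boundary of $B$.}
Let $p\colon X'_r\to X'$ be the stack of $r$th roots of all the pairs $(\Ocal(e_i),x_i)$. It has a morphism $g\colon X'_r\to\Xcal$, and we still write $E$ for $g^*E$. For $y\in\RR^k$, put
\[
L_y=\Ocal\Big(\sum\nolimits_i\lfloor ry_i\rfloor\,e_i/r\Big),\qquad E_y=p_*(E\otimes L_y).
\]
A local summand $\Ocal(\sum a_ie_i)$ of $E$ gives the summand $\Ocal(\sum\lfloor a_i+y_i\rfloor e_i)$ of $E_y$. So $E_y$ is a vector bundle on $X'$. We claim that
\begin{equation}\label{eq:same}
R^\bullet f'_*E_{uc}\cong R^\bullet\pi_*E\qquad\text{for all }u\in[0,1)^{l+1}.
\end{equation}

Increasing $u$ slightly does not change $L_{uc}$, so we may assume that $u$ is rational. By the projection formula, it is enough to show that the tautological section $\Ocal_\Xcal\to R^\bullet g_*L_{uc}$ is an isomorphism. This is a local question. Locally, $g$ is the base change along $\Xcal\to\Acal_{P'}$ of a proper birational morphism of tame toric stacks. The base change is Tor-independent: $\Xcal$ is flat over $\{x^{t_0}=0\}$, and $x^{t_0}$ is a nonzerodivisor on both toric stacks. So we may work with the toric morphism, pulled back to $A_{P'}$.

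The coarse space of its source is a toric variety $Y$, proper and birational over $A_{P'}$. Put $\theta=\sum u_jt_j$. Elements $m\in P'^{\gp}$ take values in $\frac1r\ZZ$ on the primitive ray generators $v$ of the subdivision. For such $m$,
\[
m(v)+\lfloor r\theta(v)\rfloor/r\ge0\iff m(v)+\theta(v)\ge0.
\]
Hence the direct image of $L_{uc}$ on $Y$ is $\Ocal_Y(\lfloor\dv x^\theta\rfloor)$. For every $m$, the part of the support of the fan where $m+\theta$ is negative is convex. So this sheaf has no higher cohomology; this is Demazure vanishing for $\QQ$-divisors \cite[\S9.3]{CLS}. Its sections are those of $\Ocal(\lfloor\dv x^\theta\rfloor)$ on $A_{P'}$.

Since $\Xcal\to B$ is saturated, the divisor of $x^{t_0+\dots+t_l}$ on $A_{P'}$ is reduced. As $0\le u_j<1$, we get $\lfloor\dv x^\theta\rfloor=0$ on $A_{P'}$. This proves \eqref{eq:same}.

\medskip\noindent Step 3. \emph{The Chern character of $E_y$.}
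For $J\subset\{1,\dots,k\}$ put $D_J=\bigcap_{i\in J}D_i$. Let $[D_J]^{\vir}\in A_*(D_J)$ be the refined intersection of $[X']$ with the pseudo-divisors $D_i$, $i\in J$. Over $D_J$ the bundle $E$ splits into eigenbundles $E_a$, indexed by the coefficients $a\in(\frac1r\ZZ/\ZZ)^J$ of its local summands. We omit pushforwards along closed immersions. We claim that
\begin{equation}\label{eq:parabolic}
\prod_{i=1}^k\big(e^{-y_iD_i}\td(D_i)\big)\ch(E_y)\cap[X']
=\sum_{J,a}\ch(E_a)\prod_{i\in J}\beta(a_i+y_i,D_i)\cap[D_J]^{\vir}.
\end{equation}

The direct image $p_*$ can be taken one root at a time. Each of these direct images commutes with base change, and with taking eigenbundles along the other divisors. By induction, it is therefore enough to prove a statement for one root, applied to an arbitrary cycle. So let $F$ be a vector bundle on the $r$th root stack of a single pair $(\Ocal(e),x)$, with pseudo-divisor $D$. Let $V$ be a quasi-projective variety mapping to this stack. We must show, for $y\in\RR$, that
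\begin{equation}\label{eq:oneroot}
e^{-yD}\td(D)\ch(F_y)\cap[V]=\ch(F)\cap[V]+\sum_a\ch(F_a)\,\beta(a+y,D)\cap(D\cdot[V]).
\end{equation}

Put $y_0=\lfloor ry\rfloor/r$ and $b_a=r\{a+y_0\}$. Let $\zeta$ be the tautological $r$th root of $x$ on $V$. We first show that
\begin{equation}\label{eq:modif}
e^{-y_0D}\ch(F_y)\cap[V]=\ch(F)\cap[V]+\sum_a\ch(F_a)\,\frac{e^{-b_aD/r}-1}{D}\cap(D\cdot[V]).
\end{equation}

Suppose that $\zeta\ne0$. The adjunction map $F_y(-y_0e)\to F$ is locally diagonal, with entry $\zeta^{b_a}$ on a summand $\Ocal(ae)$. Filter its cokernel by the powers of $\zeta$. The graded pieces add up to the sum of the bundles $F_a(-je/r)$, $0\le j<b_a$, on the Cartier divisor $\{\zeta=0\}$. By Riemann--Roch for this divisor, a bundle $G$ on it has Chern character
\[
\ch(G)\,\frac{1-e^{-D/r}}{D}\cap(D\cdot[V]).
\]
Summing over $j$ and $a$ gives \eqref{eq:modif}.

Suppose that $\zeta=0$. Then $F=\bigoplus F_a$ on $V$, and $D\cdot[V]={\rm c}_1\Ocal(e)\cap[V]$. The images of the maps $F_{y-j/r}\to F_y$, $0\le j\le r$, filter $F_y|_V$ by subbundles. The graded pieces are the bundles $F_a((y_0-b_a/r)e)$. Again \eqref{eq:modif} follows.

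Now multiply \eqref{eq:modif} by the series $\phi(D)=e^{-(y-y_0)D}\td(D)$. We have
\[
\phi(D)\cap[V]=[V]+\frac{\phi(D)-1}{D}\cap(D\cdot[V]),\qquad\{a+y\}=\frac{b_a}r+y-y_0.
\]
So the coefficient of $\ch(F_a)$ becomes $(\phi(D)e^{-b_aD/r}-1)/D=\beta(a+y,D)$. This proves \eqref{eq:oneroot}, and hence \eqref{eq:parabolic}.

\medskip\noindent Step 4. \emph{Averaging.}
We apply Grothendieck Riemann--Roch for projective local complete intersection morphisms \cite[Cor.~18.3.1]{Fu} to $f'$ and $E_{uc}$. By \eqref{eq:tangent} and \eqref{eq:same}, it gives
\[
\prod_j\td(\Delta_j)\,\ch(R^\bullet\pi_*E)\cap[B]=f'_*\Big(\td(T)\prod_i\td(D_i)\,\ch(E_{uc})\cap[X']\Big).
\]
Multiply both sides by $e^{-\sum u_j\Delta_j}$, whose pullback to $X'$ is $e^{-\sum(uc)_iD_i}$. Then integrate over $u\in[0,1)^{l+1}$. The factors from the base disappear, because $\int_0^1e^{-u_j\Delta_j}\td(\Delta_j)\,du_j=1$. By \eqref{eq:parabolic} we obtain the finite formula
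\begin{multline}\label{eq:finite}
\ch(R^\bullet\pi_*E)\cap[B]\\
=\sum_{J,a}f'_*\Big(\td(T)\ch(E_a)\int_{[0,1]^{l+1}}\prod_{i\in J}\beta\big(a_i+(uc)_i,D_i\big)\,du\ \cap[D_J]^{\vir}\Big).
\end{multline}

\medskip\noindent Step 5. \emph{The sum over contact orders.}
By \eqref{eq:I}, the scheme $I(X'/B)$ consists of one copy of $D_J$ for each $\nu\in\ZZ^k$ in the kernel of $c$, where $J$ is the support of $\nu$. Let $Z'$ be a connected component of this copy. Then $\ch_{Z'}(E)=\sum_ae^{\tpi\,a\cdot\nu}\ch(E_a)$.

The cone $C_{Z'}$ lies in the bundle $\bigoplus_{i\in J}\Ocal(e_i)$, whose weights are the $\nu_i$. By \eqref{eq:divisor}, it is the whole bundle if $c_{0i}=0$ for all $i\in J$. Otherwise it is the Cartier divisor in this bundle defined by $\prod x_i^{c_{0i}}$. That equation is a section of $\Ocal(t_0)$ of weight $\sum c_{0i}\nu_i=0$. In both cases, the equivariant intersection of $C_{Z'}$ with the zero section does not involve $z$. So it equals the ordinary intersection, which is $[D_J]^{\vir}|_{Z'}$. The self-intersection formula now gives
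\[
\seg_{Z'}(z)=\frac{[D_J]^{\vir}|_{Z'}}{\prod_{i\in J}(D_i+\nu_iz)}.
\]

Let $h$ be any section satisfying (A2) on $X'$. On each connected component of $D_J$, the form $\nu\mapsto\nu(h)$ satisfies the hypothesis of Lemma \ref{lem:fourier}. That lemma turns \eqref{eq:finite} into \eqref{eq:main} for $I(X'/B)$, with absolutely convergent series. All terms are linear combinations of finitely many classes, since the $D_i$ are nilpotent. This proves (ii).

Now let $f$ be admissible, and use the pullback of its section $h$ to $X'$. This pullback satisfies (A2), because $\rho^{-1}\oM_X^{\gp}\to\oM_{X'}^{\gp}$ is surjective. The classes $\td(T)$ and $\ch_{Z'}(E)$ and the integer $h_{Z'}$ are pulled back from the component $Z$ of $I(X/B)$ below $Z'$. By absolute convergence we may group the terms according to $Z$. By Lemma \ref{lem:inv}(b), each group adds up to the term of $Z$ in \eqref{eq:main}. This proves (i).
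\end{proof}

\begin{rem}
The smoothness of \eqref{eq:chart} was used only through its flatness and through the virtual tangent bundle \eqref{eq:tangent}. The same proof applies when \eqref{eq:chart} is a flat local complete intersection morphism and $T$ is its virtual tangent bundle. For instance, a twisted curve may also have cusps or other planar singularities away from its twisted points and markings.
\end{rem}

\subsection{An example: curves}\label{sect:curves}
We recover \eqref{eq:chiodo}. Put $K={\rm c}_1(\omega^{\log})$, so that $\td(T)=K/(e^K-1)$. The class $K$ vanishes on the markings and on the nodes. A nonzero contact order is either an integer $\nu$ at a marking or a pair $(\nu,-\nu)$ at a node. So (A1) holds, and the sum of the markings satisfies (A2).

Since ${\rm c}_1(\Scal)=(sK-\sum m_i[x_i])/r$, the contact order zero contributes
\[
\sum_{d\ge0}\frac{B_{d+1}(s/r)}{(d+1)!}\kappa_d-\sum_i\frac{e^{m_i\psi_i/r}-1}{\psi_i}.
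\]
By \eqref{eq:regular} and Lemma \ref{lem:fourier}, the $i$th marking contributes $e^{m_i\psi_i/r}\beta(0,-\psi_i)$. The two terms involving $\psi_i$ add up to
\[
-\frac1{\psi_i}\Big(\frac{\psi_ie^{m_i\psi_i/r}}{e^{\psi_i}-1}-1\Big)=-\sum_{d\ge0}\frac{B_{d+1}(m_i/r)}{(d+1)!}\psi_i^d.
\]

At a node the coarse curve has the equation $xy=t^r$, where $t$ defines a branch of the boundary of $\Mbar^r_{g,n}$. So $Z=\{x=y=0\}$ has multiplicity $r$. At a node of multiplicity $q$ we have $\ch_Z(\Scal)=e^{-\tpi\nu q/r}$. Ordering the branches counts each contact order twice. By \eqref{eq:regular}, the nodes contribute $\frac r2\sum_q(j_q)_*$ applied to the right hand side of \eqref{eq:node}. Partial fractions give
\[
\frac1{(-\psi+\tpi\nu)(-\widehat\psi-\tpi\nu)}=-\sum_{d\ge1}\frac{\gamma_{d-1}}{(-\tpi\nu)^{d+1}}.
\]
This proves \eqref{eq:node}, and with it \eqref{eq:chiodo}. For a root of a general line bundle $L$, the terms at the nodes acquire the factor $e^{{\rm c}_1(L)/r}$, as in \cite{CH}.

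\section{Applications}\label{sect:appl}

\subsection{Explicit formulae in higher dimension}
Suppose that the generic fibre of $f$ is smooth, and that $X$ is \'etale locally smooth over $\Spec\Ocal_B[x_0,\dots,x_N]/(x_0\cdots x_N-t)$, with the log structure generated over $M_B$ by the $x_i$. For $k\ge1$, let $f_k\colon X^{(k)}\to B$ be the scheme of points with $k+1$ ordered distinct branches. Locally it is $\{x_0=\dots=x_k=0\}$. It has conormal classes $\psi_0,\dots,\psi_k$.

Over $X^{(k)}$ the bundle $E$ splits into eigenbundles $E_a$. Here $a\in\QQ^{k+1}$ lists the exponents of $x_0,\dots,x_k$ in a local summand $\Ocal(m)$, and it is taken modulo $\ZZ^{k+1}+\QQ(1,\dots,1)$.

\begin{cor}\label{cor:nc}
In this situation,
\begin{multline*}
\ch(R^\bullet\pi_*E)\cap[B]=f_*\big(\td(T)\ch(E)\cap[X]\big)\\
+\sum_{k\ge1}\frac{(-1)^{k+1}}{(k+1)!}\sum_a(f_k)_*\big(\td(T)\ch(E_a)\,\Theta_a\cap[X^{(k)}]\big),
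\end{multline*}
where
\[
\Theta_a=\sum_{d_0,\dots,d_k\ge0}\Big(\int_0^1\prod_{i=0}^k\frac{B_{d_i+1}(\{a_i+u\})}{(d_i+1)!}\,du\Big)\psi_0^{d_0}\cdots\psi_k^{d_k}.
\]
\end{cor}

\begin{proof}
The nonzero contact orders form the disjoint union, over $k\ge1$, of the quotients of
\[
X^{(k)}\times\Big\{\nu\in(\ZZ\setminus0)^{k+1}:\sum\nu_i=0\Big\}
\]
by the free action of the symmetric group. So $f$ is admissible with $h=0$. Since the generic fibre is smooth, $t$ is a nonzerodivisor, and $x_0,\dots,x_k$ is a regular sequence on $X$. Apply Theorem \ref{thm:main}, formula \eqref{eq:regular}, and Lemma \ref{lem:fourier} with $c=(1,\dots,1)$.
\end{proof}

If $E$ is an $r$th root of $(\omega^{\log})^{\otimes s}$, then $\ch(E)=e^{-s\,{\rm c}_1(T)/r}$, and only one $a$ occurs on each component of $X^{(k)}$. The formula then involves only the Chern classes of $T$ and the classes $\psi_i$, exactly as \eqref{eq:chiodo} does.

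\begin{exa}[a general toric singularity]
Let $B$ be a smooth curve, and let $\sigma$ be the cone over a lattice polytope $\Pi$ of dimension $d$. Suppose that near a point $x$ the family is modelled on the toric variety of $\sigma$ at its fixed point, with $f$ given by the height. In general this is neither a complete intersection nor a quotient singularity. The contact orders at $x$ are the lattice vectors $\nu$ of height zero. If $\nu$ is parallel to no facet of $\Pi$, its component $Z$ is supported at $x$. Then $\seg_Z$ is the equivariant multiplicity of the fixed point \cite{Br}:
\[
\seg_Z(\tpi)=(\tpi)^{-d-1}\,e_\sigma(\nu)\,[x].
\]
Here $e_\sigma$ is the rational function which equals $\int_{\sigma^\vee}e^{-\langle m,\xi\rangle}dm$ for $\xi$ in the interior of $\sigma$.
\end{exa}

\subsection{Relations for Hodge bundles}
For stable curves and $E=\Ocal$, the following identity is Mumford's relation $c(\mathbb H\oplus\mathbb H^\vee)=1$ for the Hodge bundle $\mathbb H$. For smooth complex varieties with normal crossings divisors, compare \cite{EV,IS2}.

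\begin{cor}\label{cor:dR}
For every twisted family of relative dimension $d$ and every vector bundle $E$ on it,
\[
\sum_p(-1)^p\ch R^\bullet\pi_*\big(E\otimes{\textstyle\bigwedge^p}T^\vee\big)\cap[B]=f_*\big({\rm c}_d(T)\ch(E)\cap[X]\big).
\]
\end{cor}

\begin{proof}
It is enough to prove this after an alteration, so we can use Theorem \ref{thm:main}(ii). We have $\td(T)\sum_p(-1)^p\ch\bigwedge^pT^\vee={\rm c}_d(T)$. Let $Z$ be a component with $\nu\ne0$, and let $\nu_0$ be the primitive contact order of which $\nu$ is a positive multiple. The map $d\log m\mapsto\nu_0(m)$, extended by zero on differentials of functions, is a surjection $T^\vee|_Z\to\Ocal_Z$. So ${\rm c}_d(T)$ vanishes on $Z$, and only the contact order zero contributes. Its term is the stated one, because $\rho_*[X']=[X]$.
\end{proof}

\begin{exa}[degenerating abelian varieties]
Let $f$ be admissible, of relative dimension $g\ge1$, and without horizontal boundary. Suppose that $T=f^*\mathbb H^\vee$ and $R^qf_*\Ocal=\bigwedge^q\mathbb H^\vee$, as for toroidal compactifications of abelian schemes \cite[Ch.~VI]{FC}. For $E=\Ocal$, the left hand side of \eqref{eq:main} is ${\rm c}_g(\mathbb H)\td(\mathbb H)^{-1}\cap[B]$. The contact order zero contributes nothing. So we obtain an expression supported on the boundary:
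\[
{\rm c}_g(\mathbb H)\cap[B]=\td(\mathbb H\oplus\mathbb H^\vee)\cap\sum_{Z:\ \nu\ne0}(f_Z)_*\seg_Z(\tpi).
\]
For $g=1$ and boundary class $\delta$, it gives ${\rm c}_1(\mathbb H)=\delta\sum_{\nu\ne0}(2\pi\nu)^{-2}=\delta/12$.
\end{exa}

\end{document}
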